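# Instance-Optimal Testing of Symmetric Properties: Entropy, Convexity, and the Exponent 59/56

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blanc, Canonne and Waingarten showed that non-uniformity of any distribution can be detected with $\tilde O(\mathrm{opt})$ samples, where $\mathrm{opt}$ is the cost of the best test that knows the distribution up to relabeling. They asked whether the same is true of high entropy, and raised the possibility that it is true of every convex symmetric property.

We settle both questions. First, $\tilde O(\mathrm{opt})$ samples suffice for entropy and for a broad class of piecewise analytic properties. This class includes all conditions on Rényi entropies, support size and distance to uniformity. Second, convexity is not enough: the optimal sample complexity for the class of convex symmetric properties is $\mathrm{opt}^{59/56\pm o(1)}$. Both upper bounds are attained by the same tester and are independent of the domain size.

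## 1 Introduction

You have been asked to audit a random number generator. The vendor concedes that its output is not uniform, but guarantees twenty bits of entropy per symbol. If the guarantee is false, you would like to find out quickly. Worst-case theory tells you to budget about $n/\log n$ samples for an alphabet of size $n$. Yet many defects show up much sooner: a stuck output after a handful of samples, a short list of favorite symbols after a few collisions. An auditor who had been told the shape of the defect could design a test for it. *Can you do nearly as well without being told?*

When the guarantee is exact uniformity, Blanc, Canonne and Waingarten [BCW25] showed that you can. They left open which other properties allow this, singling out high entropy and, more generally, convex symmetric properties. This paper answers those questions.

### 1.1 The Setting and Our Results

Let $\Delta_n$ be the set of distributions on $[n]$. A property $\mathcal P\subseteq\Delta_n$ is *symmetric* if it is closed under relabeling. We use the benchmark of [BCW25].

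**Definition 1.1 (Competing against relabelings).** For symmetric $\mathcal P$, let $\mathrm{opt}_{\mathcal P}(p)\in\mathbb N\cup\{\infty\}$ be the least number of samples with which some test accepts each $q\in\mathcal P$, and rejects each relabeling of $p$, with probability at least $9/10$.

An *$m$-tester* with error $\delta\le 1/3$ accepts each $q\in\mathcal P$, and rejects *every* $p$ with $\mathrm{opt}_{\mathcal P}(p)\le m$, with probability at least $1-\delta$.

Our first result concerns properties defined by sums $\sum_i f(q_i)$ in which $f$ has few singularities.

**Definition 1.2 (Tame properties).** Let $V$ be a finite-dimensional space of real functions on $[0,1]$ containing $x\mapsto x$, and let $D\ge1$. We call $V$ *$(K,D)$-tame* if there is a set $\Sigma\subset[0,1]$ of at most $K$ points, including $0$ and $1$, such that the following holds. For all $f\in V$ and $x\notin\Sigma$, with $\rho=\mathrm{dist}(x,\Sigma)$, the function $f$ extends holomorphically from $(x-\rho,x+\rho)$ to the disc $|z-x|<\rho$, and
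$$\max_{|z-x|\le\rho/2}|f'(z)|\le 2^D\max_{|z-x|\le\rho/4}|f'(z)|.$$
Write $q'\equiv_V q$ if $\sum_i f(q_i')=\sum_i f(q_i)$ for all $f\in V$. A property $\mathcal P$ is *$(K,D)$-tame* if for each $q\in\mathcal P$ there is a $(K,D)$-tame space $V$ such that every distribution $q'\equiv_V q$ lies in $\mathcal P$.

The following are tame, with $K$ and $D$ independent of $n$ (Appendix A.1):

- any condition on Shannon entropy, Rényi entropies of fixed orders, support size, and total variation or Hellinger distance to uniform, including joint conditions;
- any condition on min-entropy, or on the mass of the $k$ heaviest elements;
- being uniform on some subset.

**Theorem 1 (Tame properties).** *Every $(K,D)$-tame property has an $m$-tester using*
$$O\big(m\cdot KD^{12}\log^{13}(KDm)\log(1/\delta)\big)$$
*samples. In particular, high entropy can be tested with $\tilde O(\mathrm{opt})$ samples.*

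For general convex properties the overhead is polynomial, and we determine its exponent.

**Theorem 2 (Convex properties, upper bound).** *For every $\eta>0$, every convex symmetric property has an $m$-tester using $O_\eta(m^{59/56+\eta}\log(1/\delta))$ samples.*

**Theorem 3 (Convex properties, lower bound).** *For every $\eta>0$ and all large $m$, there are $n\le m$ and a convex symmetric $\mathcal P\subseteq\Delta_n$ for which every $m$-tester needs $m^{59/56-\eta}$ samples. One can take $\mathcal P=\{q:\sum_i f(q_i)\le t\}$ with $f$ convex and piecewise linear.*

These results extend to the *tracking* model of [BCW25]. There, an algorithm reads a stream of samples, and may ever reject a member of $\mathcal P$ only with probability at most $\delta$. It is $c$-competitive if it rejects $p$ after at most $c\cdot\mathrm{opt}_{\mathcal P}(p)$ samples in expectation.

**Corollary 1.3.** *For fixed $K,D,\delta$, tame properties have $\mathrm{polylog}(\mathrm{opt})$-competitive trackers. The optimal competitive ratio for the class of convex symmetric properties is $\mathrm{opt}^{3/56\pm o(1)}$.*

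**Remark 1.4.** The last question in [BCW25] is whether linear relabelings give an attainable benchmark for the property of being uniform on a subspace of $\mathbb F_2^d$. A short counting argument shows that they do not (Appendix A.2).

### 1.2 Related work

**Competitive testing.** Before [BCW25], Acharya et al. [ADJ+11, ADJ+12] studied a similar benchmark for closeness testing, and proved bounds of $\tilde\Omega(m^{7/6})$ and $\tilde O(m^{3/2})$. Instance-specific bounds are known for the collision probability [BC17, Ada26]. Hao and Orlitsky [HO20] give per-instance guarantees for entropy and other functionals, but their competitor is the empirical estimator.

**Symmetric properties.** General methods include Valiant's canonical tester [Val11], linear programming [VV11], polynomial approximation [JVHW15, WY16], profile maximum likelihood [ADOS17] and local moment matching [HJW18]. Their optimality guarantees are relative to the worst case. Our tester is a variant of local moment matching, run on all intervals of counts as in [BCW25].

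**Techniques.** Section 5 builds on the expansion of permutation mixtures due to Han and Niles-Weed [HNW24]. Theorem 3 uses moment-matching priors, as in [LNS99, CL11]. Blanchard, Carpentier and Gutzeit [BCG18] used such priors for convex null hypotheses in a Gaussian model without symmetry. Lemma 7.1 is in the spirit of the Fefferman–Phong analysis of nonnegative $C^4$ functions [FP78].

### 1.3 Future work: Efficiency and logarithms

Our results concern sample complexity, and we do not bound running time. The tester of [BCW25] is efficient, and on uniformity it loses fewer logarithms than ours. A polynomial-time instance-optimal tester for entropy remains open. So does a constant competitive ratio for entropy testing, which would also recover the $n/\log n$ worst-case bound.

## 2 Technical Overview

Our tester builds a confidence set of *plausible* distributions from about $M$ samples, and accepts if that set meets $\mathcal P$. Suppose it accepts $p$ because some $q\in\mathcal P$ is plausible. We must show that $\mathrm{opt}_{\mathcal P}(p)$ is large.

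The distribution $q$ itself need not witness this. The domain splits into many *cells* of elements with similar counts. Within one cell, $p$ and $q$ look alike, but an informed test can add up tiny biases over all cells. We therefore construct a third distribution $q'$ that inherits membership in $\mathcal P$ from $q$ and is indistinguishable from $p$ up to relabeling.

**Tame properties.** We can afford to copy $q$ on polylogarithmically many cells, and we do so near the singularities. Elsewhere we start from $p$ and perturb it until every sum $\sum_i f(q_i')$ takes exactly the right value. This requires a well-conditioned Jacobian. A determinant argument shows that only a few cells can spoil the conditioning, and we copy those too.

**Convex properties.** Here $q'$ will be an average of relabelings of $q$. By duality, the obstruction is a polynomial $g$ lying below a convex function $\phi$. If $g$ is concave, it can be replaced by a line, which is harmless. We show that every other harmful $g$ has a double tangent, and hence is controlled by its *fourth* derivative.

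**Where the exponent comes from.** The lower bound realizes this quartic obstruction. Take $B$ clusters of $k$ elements each, spaced one standard deviation apart. This uses $m\approx kB^3$ samples. Give each cluster a width of $\epsilon$ standard deviations.

- Convexity makes slopes accumulate across clusters, which forces $k\epsilon^2\gtrsim B$.
- An informed test pools the fourth moments of all clusters, and needs $Bk\epsilon^8\gtrsim1$.
- An uninformed test with $s$ times as many samples must resolve each fourth moment separately, and needs $k(s\epsilon^2)^4\gtrsim1$.

Equality throughout gives $k=B^{5/3}$ and $s=B^{1/4}=m^{3/56}$.

## 3 Preliminaries

We write $\mathbb D(z,r)$ for a closed complex disc, and $\lambda_A$ for the restriction of a vector to an index set $A$. Squared Hellinger distance is $H^2(P,Q)=\sum_x(\sqrt{P(x)}-\sqrt{Q(x)})^2$. It is subadditive over products, and $d_{\rm TV}^2\le H^2\le\chi^2$.

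Let $\mathrm{Perm}(P_1,\dots,P_k)$ be the law of independent draws from the $P_i$, listed in uniformly random order. For nonnegative vectors $\lambda,\mu$, put
$$\mathsf h(\lambda,\mu)=H\big(\mathrm{Perm}((\mathrm{Poi}(\lambda_i))_i),\ \mathrm{Perm}((\mathrm{Poi}(\mu_i))_i)\big).$$
This satisfies the triangle inequality. Subadditivity and data processing give the next fact.

**Fact 3.1.** *For any partition $(A_j)$ of the indices, $\mathsf h^2(\lambda,\mu)\le\sum_j\mathsf h^2(\lambda_{A_j},\mu_{A_j})$. Also, $\mathsf h^2(\lambda,\mu)\le\sum_i(\sqrt{\lambda_i}-\sqrt{\mu_i})^2$.*

We use the Poisson Chernoff bound, and Parseval's identity for Charlier polynomials.

**Fact 3.2.** *Let $Y\sim\mathrm{Poi}(\lambda)$. Then $\Pr[|\sqrt Y-\sqrt\lambda|>t]\le2e^{-t^2}$. If $\psi$ is bounded or a polynomial, and $g(\lambda)=\mathbb E\psi(Y)$, then*
$$\mathrm{Var}\,\psi(Y)=\sum_{r\ge1}\lambda^r g^{(r)}(\lambda)^2/r!.$$

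A polynomial $g(\lambda)$ has an unbiased estimator $\hat g(Y)$, obtained by replacing powers with falling factorials.

**Fact 3.3.** *For $c\ge1$ and complex $|v|\le1/2$, let $\mathcal K_v(y)=e^{-v\sqrt c}(1+v/\sqrt c)^y$. For real $v$, this is the likelihood ratio of $\mathrm{Poi}(c+v\sqrt c)$ to $\mathrm{Poi}(c)$. For every real $r$, we have $\mathbb E_{\mathrm{Poi}(c)}|\mathcal K_v|^r=O_r(1)$.*

Indeed, the logarithm of this expectation is $-r\sqrt c\,\mathrm{Re}\,v+c(|1+v/\sqrt c|^r-1)=O_r(|v|^2)$.

## 4 The interval-moment tester

Fix a large $M$ and an integer $L\ge4\log_2M$. For $A\subseteq[n]$, define the seminorm $\sigma_{A,\lambda}$ by
$$\sigma_{A,\lambda}(g)^2=\sum_{i\in A}\sum_{r=1}^L\lambda_i^r\,g^{(r)}(\lambda_i)^2/r!.$$

> **Algorithm 1.**
>
> 1. Draw $\mathrm{Poi}(M)$ samples, with counts $X_i$. A *run* is a set $\{i:X_i\in I\}$, where $I$ is an interval.
> 2. Draw $\Theta(\log M)$ further independent batches of $\mathrm{Poi}(M)$ samples.
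> 3. Call $q\in\Delta_n$ *plausible* if $\mu=Mq$ meets two conditions.
>    - (a) $|\sqrt{\mu_i}-\sqrt{X_i}|\le\sqrt L$ for all $i$.
>    - (b) For each run $A$, more than half of the batches have counts $Y$ such that, for all real polynomials $g$ of degree at most $L$,
>    $$\Big|\sum_{i\in A}\big(\hat g(Y_i)-g(\mu_i)\big)\Big|\le\sqrt{10L}\,\sigma_{A,\mu}(g).$$
> 4. Accept if and only if some $q\in\mathcal P$ is plausible.

**Lemma 4.1.** *The sampled distribution $p$ is plausible with probability $1-O(1/M)$.*

*Proof.* Let $\lambda=Mp$. At most $M^3$ elements have $\lambda_i>M^{-2}$, and each violates (a) with probability at most $2e^{-L}$. Any other element violates (a) only if $X_i\ge2$. These events have total probability at most $\sum\lambda_i^2\le1/M$.

For (b), condition on $X$. Except with probability $e^{-\Omega(M)}$, there are $O(M^2)$ runs. For a fixed run and batch, the centered statistics in (b) form a space of dimension at most $L$, with standard deviation $\sigma_{A,\lambda}(g)$. By Markov's inequality, the squares of an orthonormal basis sum to at most $10L$ with probability at least $9/10$. In that event the batch passes, by Cauchy–Schwarz. Hoeffding's inequality and a union bound finish the proof. ∎

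From here through Section 7, fix the data and two plausible distributions $p,q$. Write $\lambda=Mp$ and $\mu=Mq$. Soundness will follow from two deterministic statements.

**Theorem 4 (Tame transfer).** *There is an absolute constant $C$ with the following property. Let $V$ be $(K,D)$-tame, $M\ge C$, $L\ge CD\log M$, and $\theta=1/(CKL^{12})\ge1/M$. Then some distribution $q'\equiv_Vq$ has $\mathsf h(\theta Mp,\theta Mq')\le1/4$.*

**Theorem 5 (Convex transfer).** *Fix $0<\eta<1/100$. Let $M$ be large in terms of $\eta$, and let $L=\lceil4\log_2M\rceil$. There are $\theta\ge M^{-3/59-5\eta}$ and a convex combination $q'$ of relabelings of $q$ such that $\mathsf h(\theta Mp,\theta Mq')\le1/4$.*

We record two estimates. Any two majorities intersect, so for each run $A$ and each polynomial $g$ of degree at most $L$,
$$\Big|\sum_{i\in A}\big(g(\lambda_i)-g(\mu_i)\big)\Big|\le\sqrt{10L}\,\big(\sigma_{A,\lambda}(g)+\sigma_{A,\mu}(g)\big).\tag{1}$$
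If $g$ is holomorphic with $|g'|\le b_i$ on $\mathbb D(\lambda_i,\sqrt{2L\lambda_i})$, then Cauchy's estimates and $(r-1)!\le L^{r-1}$ give
$$\sigma_{A,\lambda}(g)^2\le2\sum_{i\in A}\lambda_ib_i^2.\tag{2}$$

For $w\ge\sqrt L$, the *cells of width $w$* are the runs $A_j=\{i:jw\le\sqrt{X_i}<(j+1)w\}$, $j\ge0$. Put
$$c_j=j^2w^2,\qquad r_j=10(j+1)w^2,\qquad\mathbb D_j=\mathbb D(c_j,r_j).$$
For $i\in A_j$, condition (a) puts $\sqrt{\lambda_i}$ and $\sqrt{\mu_i}$ in $[(j-1)w,(j+2)w]$. Hence $\lambda_i$ and $\mu_i$ lie within $4(j+1)w^2$ of $c_j$, and the discs required by (2) lie in $\mathbb D_j$.

## 5 Two structural results for permutation distributions

The first result says that copying one cell of $q$ is cheap.

**Lemma 5.1 (Copying a cell).** *If $A$ is a cell of width $w$ and $1/M\le\theta\le1$, then $\mathsf h^2(\theta\lambda_A,\theta\mu_A)=O(\theta w^2)$.*

The second bounds $\mathsf h$ by moment differences. Its error term is small enough to sum over polynomially many parts.

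**Lemma 5.2 (Matching moments).** *Fix an integer $R\ge2$. Let $c\ge1$, $0<\epsilon\le1$ and $x,z\in[-1,1]^k$. Suppose that $|\sum_i(x_i^l-z_i^l)|\le\Delta\sqrt k$ for $1\le l\le R$. Then*
$$\mathsf h^2\big(c+\epsilon\sqrt c\,x,\ c+\epsilon\sqrt c\,z\big)=O_R(\Delta^2+k\epsilon^{2R}).$$

### 5.1 An orthogonal expansion

Let $P_1,\dots,P_k\ll Q$, with $\psi_i=P_i/Q-1\in L^2(Q)$. Define
$$E_\ell=\sum_{i_1<\dots<i_\ell}\mathrm{Sym}(\psi_{i_1}\otimes\dots\otimes\psi_{i_\ell}),\qquad U_\ell(y)=\binom k\ell^{-1}\sum_{|S|=\ell}E_\ell(y_S),$$
where $\mathrm{Sym}$ averages over permutations of the arguments. Expanding the product shows that $\mathrm{Perm}(P_1,\dots,P_k)$ has likelihood ratio $1+\sum_{\ell=1}^kU_\ell$ with respect to $Q^k$. Each $E_\ell$ has mean zero in each argument. So terms with different $S$ are orthogonal, and $\|U_\ell\|_2^2=\|E_\ell\|_2^2/\binom k\ell$.

The following is a variant of an estimate in [HNW24], which treats the case $\sum_i\psi_i=0$.

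**Proposition 5.3.** *If $ka^2=\|\sum_i\psi_i\|_2^2+\sum_i\|\psi_i\|_2^2$, then $\|U_\ell\|_2\le(5a)^\ell$.*

*Proof.* Take circular complex Gaussians with $\mathbb E\xi_i\bar\xi_j=\langle\psi_i,\psi_j\rangle$. By Wick's formula, the elementary symmetric polynomial $e_\ell$ satisfies $\mathbb E|e_\ell(\xi)|^2=\ell!\,\|E_\ell\|_2^2$.

Put $W^2=|\sum\xi_i|^2+\sum|\xi_i|^2$. Since $|1+\zeta|\le e^{\mathrm{Re}\,\zeta+|\zeta|^2/2}$, we have $|\prod_i(1+t\xi_i)|\le e^{3\ell/2}$ on the circle $|t|=\sqrt\ell/W$. Cauchy's estimate gives $|e_\ell(\xi)|^2\le(e^3W^2/\ell)^\ell$. Minkowski's inequality gives $\mathbb EW^{2\ell}\le\ell!\,(ka^2)^\ell$. Now use $\binom k\ell\ge(k/\ell)^\ell$ and $e^3<25$. ∎

### 5.2 Proof of Lemma 5.1

We may assume that $\theta w^2$ is below a small constant. Let $A=A_j$ and $k=|A|$. Let $P_i=\mathrm{Poi}(\theta\lambda_i)$ have average $\bar P$ over $A$, and define $\bar Q$ likewise from $\mu$.

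Apply Proposition 5.3 with reference measure $\bar P$. Then $U_1=0$, and
$$a^2\le\sum_y\max_iP_i(y)-1\le6w\sqrt\theta.$$
The last step holds because the numbers $\sqrt{\theta\lambda_i}$ lie in an interval of length $3w\sqrt\theta$, and $\sum_y|\partial_u\mathrm{Poi}(u^2)(y)|\le2$. Hence $H^2(\mathrm{Perm}((P_i)_i),\bar P^k)=O(a^4)=O(\theta w^2)$, and the same holds for $\mu$.

It remains to bound
$$H^2(\bar P^k,\bar Q^k)\le Z:=k\sum_y\frac{(\bar P(y)-\bar Q(y))^2}{\bar P(y)+\bar Q(y)}.$$
Let $\psi=(\bar P-\bar Q)/(\bar P+\bar Q)$, with $0/0=0$, and let $g(z)=e^{-\theta z}\sum_y\psi(y)(\theta z)^y/y!$. Then $\sum_A(g(\lambda_i)-g(\mu_i))=Z$. By Fact 3.2 and $\theta^r\le\theta$,
$$\sigma_{A,\lambda}(g)^2+\sigma_{A,\mu}(g)^2\le\theta Z.$$

Next we replace $g$ by a polynomial. We have $|g(z)|\le e^{\theta(|z|-\mathrm{Re}\,z)}$, and $|z|-\mathrm{Re}\,z=O(w^2)$ on $\mathbb D(c_j,4r_j)$. This is clear for $j\le100$. For larger $j$, use $\mathrm{Re}\,z\ge c_j/2$ and $|z|-\mathrm{Re}\,z\le(\mathrm{Im}\,z)^2/(2\,\mathrm{Re}\,z)$.

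So $g=O(1)$ on that disc, and its degree-$L$ Taylor polynomial $\tilde g$ at $c_j$ has $|g'-\tilde g'|=O(2^{-L})$ on $\mathbb D_j$. Apply (1) to $\tilde g$ and (2) to $g-\tilde g$. Since the rates sum to $M$,
$$Z\le\sqrt{20L\theta Z}+O\big((M+\sqrt{LM})2^{-L}\big)\le\sqrt{20L\theta Z}+O(1/M).$$
Thus $Z=O(\theta L)=O(\theta w^2)$. ∎

### 5.3 Proof of Lemma 5.2

Constants here depend on $R$. Put $\Delta'=\Delta+\sqrt k\,\epsilon^R$. We may assume that $\Delta'$, and hence $\epsilon$, is below a small constant.

Let $Q$ be the average of the laws $\mathrm{Poi}(c+\epsilon\sqrt c\,x_i)$, and let $\psi_t=\mathcal K_{\epsilon t}\,\mathrm{Poi}(c)/Q-1$. Fact 3.3, Jensen and Cauchy–Schwarz give $\|\psi_t\|_{L^{2R}(Q)}=O(1)$ for complex $|t|\le1/(2\epsilon)$. So for $b\le R$, the $l$-th Taylor coefficient of $t\mapsto\psi_t^{\otimes b}$ has $L^{2R}$ norm $O((2\epsilon)^l)$.

Set $\pi_b(x)=\sum_i\psi_{x_i}^{\otimes b}$. Since $\pi_1(x)=0$, we obtain $\|\psi_t\|_{2R}=O(\epsilon)$ on $[-1,1]$. The moment hypothesis gives
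$$\|\pi_b(x)-\pi_b(z)\|_{2R}=O(\epsilon\Delta'\sqrt k),\qquad\|\pi_b(x)\|_{2R},\ \|\pi_b(z)\|_{2R}=O(\epsilon k^{b/2}).$$
By Newton's identities, $E_\ell$ is a fixed linear combination of symmetrized products of the $\pi_b$, with indices summing to $\ell$. Hence, for $\ell\le\min(R,k)$,
$$\|E_\ell(x)-E_\ell(z)\|_2=O(\Delta'k^{\ell/2}),\qquad\|E_\ell(x)\|_{2R}=O(\epsilon k^{\ell/2}).$$
Proposition 5.3 applies to both vectors with $a=O(\epsilon)$, so the levels $\ell>R$ have total $L^2$ norm $O(\epsilon^R)$. The two likelihood ratios $f_x,f_z$ with respect to $Q^k$ therefore satisfy $\|f_x-f_z\|_2=O(\Delta')$.

To pass to Hellinger distance, we show that $f_x$ is rarely small. Expand $\mathbb E\,U_\ell(x)^{2R}$ for $\ell\le R$. A tuple of sets $S$ contributes only if no index occurs exactly once, and there are $O(k^{\ell R})$ such tuples. Hölder's inequality then gives $\|U_\ell(x)\|_{2R}=O(\epsilon)$. Applying Markov's inequality separately to the low and high levels yields $Q^k(f_x<1/2)=O(\epsilon^{2R})$. Finally, integrate the pointwise bound
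$$(\sqrt{f_x}-\sqrt{f_z})^2\le2(f_x-f_z)^2+\mathbf 1[f_x<1/2].\qquad∎$$

## 6 Tame properties: Proof of Theorem 4

Rescale $V$ and $\Sigma$ from $[0,1]$ to $[0,M]$. Let $\rho(t)=\mathrm{dist}(t,\Sigma)$ for $t\le M$, and $\rho(t)=0$ otherwise. We use cells of width $w=2C_1L^3$, where $C_1\ge1$ is the absolute constant in (5) below. That constant does not depend on $w$.

### 6.1 Blocks and pruning

Scan the cells in increasing order, up to the last nonempty one. If $\rho(c_j)<20r_j$, call cell $j$ *singular* and move on. Otherwise set $x=c_j$ and $\rho=\rho(x)$, form a *block* from all cells with centers in $[x,x+\rho/8]$, and resume after it.

A singular index is within $O(1)$ of $\sqrt s/w$ for some $s\in\Sigma$. So there are $O(K)$ singular cells. The intervals $[x,x+\rho/8]$ are disjoint, and each contributes at least $1/9$ to $\int_{\rho(t)\ge1}dt/\rho(t)\le2K\ln M$. So there are $O(K\log M)$ blocks.

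Fix a block and write $k_j=|A_j|$. Since $\rho\le x$, its indices are at least $200$ and within a factor $1.07$ of each other. It follows that:

- every disc $\mathbb D(c_j,2r_j)$ lies in $\mathbb D(x,\rho/4)$, whose real points lie in $[3x/4,5x/4]$;
- distinct centers are at least $r_j/6$ apart;
- $\sum_jk_j\le M$.

**Lemma 6.1 (Pruning).** *One can discard $O(L^5)$ cells of the block so that the remaining nonempty cells $\mathcal F$ satisfy, for every real polynomial $\phi$ of degree less than $L$,*
$$\sum_{j\in\mathcal F}k_j\max_{\mathbb D_j}|\phi|^2\le50\sum_{j\in\mathcal F}k_j\min_{\mathbb D_j}|\phi|^2.$$

*Proof.* For a nonempty cell, let $Q_j(\phi)$ be $k_j$ times the mean of $|\phi|^2$ on the circle $|z-c_j|=2r_j$. This is a positive definite quadratic form. Parseval and Cauchy–Schwarz give $k_j\max_{\mathbb D_j}|\phi|^2\le\frac43Q_j(\phi)$. They also give $Q_l\le M^{O(L)}Q_j$ for any two such cells.

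Call $j$ *good* for $\phi\ne0$ if $\phi$ has no root within $4Lr_j$ of $c_j$. Then $|\phi/\phi(c_j)|\in[1/2,2]$ on $\mathbb D(c_j,2r_j)$, so $Q_j(\phi)\le16k_j\min_{\mathbb D_j}|\phi|^2$. Each root spoils $O(L)$ cells, so at most $b=O(L^2)$ cells are not good.

Start with all nonempty cells, and let $S=\sum_{j\in\mathcal F}Q_j$. While some $j\in\mathcal F$ and $\phi$ satisfy $Q_j(\phi)>S(\phi)/(2b)$, discard $j$. Each step multiplies $\det S$ by at most $1-1/(2b)$. As long as a cell remains, $\det S$ is at least $M^{-O(L^2)}$ times its initial value. So there are $O(bL^2\log M)=O(L^5)$ steps.

At termination, the good cells carry at least half of $S(\phi)$ for every $\phi$. Since $\frac43\cdot2\cdot16\le50$, the lemma follows. ∎

### 6.2 Matching the functionals exactly

**Lemma 6.2.** *Let $A=\bigcup_{j\in\mathcal F}A_j$. There is $z\in[0,M]^A$ such that $\sum_Af(z_i)=\sum_Af(\mu_i)$ for all $f\in V$, and $\sum_A(\sqrt{z_i}-\sqrt{\lambda_i})^2=O(w^2)$.*

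*Proof.* For $f\in V$, let $\tilde f$ be its degree-$L$ Taylor polynomial at $x$, and let $\beta=\max_{\mathbb D(x,\rho/2)}|f'|$. Then $|f'-\tilde f'|\le2^{1-L}\beta$ on $\mathbb D(x,\rho/4)$.

The disc $\mathbb D(c_j,\rho(c_j)/2)$ contains $\mathbb D(x,\rho/4)$, so by tameness $|f'|$ reaches $2^{-D}\beta$ on it. By tameness at $c_j$ and Hadamard's three-circle theorem, each halving of the radius loses at most a factor $2^D$. Thus $\max_{\mathbb D_j}|f'|\ge(2M)^{-D}\beta$. As $L\ge CD\log M$,
$$\max_{\mathbb D_j}|f'-\tilde f'|\le M^{-1}\max_{\mathbb D_j}|f'|.\tag{3}$$

Define the seminorm $\|f\|^2=\sum_{j\in\mathcal F}k_j\max_{\mathbb D_j}|f'|^2$. Let $\Omega\subset\mathbb R^A$ be the open box given by $|z_i-c_j|<r_j$ for $i\in A_j$. Lemma 6.1 applied to $\tilde f'$, together with (3), gives
$$\big\|(f'(z_i))_{i\in A}\big\|_2\ge\|f\|/10\qquad\text{for all }z\in\Omega.\tag{4}$$

Let $\delta(f)=\sum_A(f(\mu_i)-f(\lambda_i))$. The set $A$ is a disjoint union of $O(L^5)$ runs. So (1), (2) and Cauchy–Schwarz give $|\delta(\tilde f)|=O(L^3\sqrt x)\|f\|$. By (3), $|\delta(f-\tilde f)|\le(x/M)\sqrt M\,\|f\|\le\sqrt x\,\|f\|$. Hence, for an absolute constant $C_1$,
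$$|\delta(f)|\le C_1L^3\sqrt x\,\|f\|.\tag{5}$$

For $z\in\Omega$, consider the linear system
$$\sum_{i\in A}f'(z_i)v_i=\delta(f)\qquad(f\in V).$$
By (4) and (5), it is consistent and its rank does not depend on $z$. Its minimum-norm solution $v(z)$ is therefore smooth in $z$, and $\|v(z)\|_2\le10C_1L^3\sqrt x=5w\sqrt x$.

The point $\lambda_A$ is at distance at least $6w\sqrt x$ from the boundary of $\Omega$. So the flow $\dot z=v(z)$ started at $\lambda_A$ exists up to time $1$. Along it, $\sum_Af(z_i)$ changes at the constant rate $\delta(f)$. The endpoint has the required sums, and
$$\sum_A(\sqrt{z_i}-\sqrt{\lambda_i})^2\le\frac{\|z-\lambda_A\|_2^2}{3x}=O(w^2).\qquad∎$$

*Proof of Theorem 4.* Set $z=\mu$ on the $O(KL^6)$ singular or discarded cells, and use Lemma 6.2 on the rest of each block. Then $\sum_if(z_i)=\sum_if(\mu_i)$ for all $f\in V$. Since $V$ contains the identity, $q'=z/M$ is a distribution. By Fact 3.1 and Lemma 5.1,
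$$\mathsf h^2(\theta\lambda,\theta z)=O(KL^6\theta w^2)=O(\theta KL^{12}).$$
This is at most $1/16$ when $C$ is large. ∎

## 7 Convex properties: Proof of Theorem 5

Set
$$T=\lceil M^{3/118+\eta}\rceil,\qquad\theta=T^{-2}M^{-2\eta},\qquad R=\lceil4/\eta\rceil.$$
In this section, polynomials have degree at most $R$, constants depend on $\eta$, and $\lesssim$ also hides powers of $\log M$. We freely use the equivalence of norms on polynomials of bounded degree.

### 7.1 Separating a polynomial from a convex function

Let $g$ be a polynomial and $\phi$ a convex $\beta$-Lipschitz function, with $g\le\phi$ on $[-2,2]$. Write $G_\ell=\max_{[-2,2]}|g^{(\ell)}|$. An *$(a,b)$-separator* is a polynomial $s$ such that $g\le s\le\phi+b$ on $[-1,1]$ and $|s'|\le a$ on $[-2,2]$.

**Lemma 7.1.** *The following separators exist:*

1. *an $(O(\beta),0)$-separator, unless $g''$ has an isolated zero in $[-2,2]$;*
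2. *an $(O(\beta+G_4),0)$-separator;*
3. *for each $0<\epsilon\le1$, an $(O(\beta\epsilon^{-3}+G_5),\,O(\beta\epsilon))$-separator.*

*Proof.* Normalize $\phi(0)=0$. If $g\ge-4\beta$ throughout $[1,2]$ or throughout $[-2,-1]$, then $|g|\le4\beta$ on a unit interval. In that case $s=g$ proves all three claims.

Otherwise, choose $w_1\in[-2,-1]$ and $w_2\in[1,2]$ with $g(w_i)<-4\beta$. Let $\bar g$ be the least concave majorant of $g$ on $[w_1,w_2]$. Suppose first that $\bar g\le\phi$ on $[-1,1]$. Extend $\phi$ to a convex $\beta$-Lipschitz function on $\mathbb R$. Some line lies above $\bar g$ on $[-1,1]$ and below $\phi$ on $\mathbb R$. Its slope is at most $\beta$ in absolute value, which again proves all three claims.

So suppose that $\bar g(t_0)>\phi(t_0)$ for some $t_0\in[-1,1]$. Then there is a line $\ell\ge g$ on $[w_1,w_2]$ that meets $g$ at points $t_1<t_0<t_2$ and has $\ell(t_0)=\bar g(t_0)$. Since $\ell\le\phi$ at $t_1$ and $t_2$, while $\ell>\phi$ at $t_0$, its slope is at most $\beta$ in absolute value. Thus $\ell\ge-4\beta$ on $[-2,2]$, so $t_1$ and $t_2$ are interior to $[w_1,w_2]$.

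They are therefore double zeros of the nonzero polynomial $e=\ell-g$. By Rolle's theorem, $g''$ has an isolated zero, which settles claim 1. By the Hermite remainder formula, for each $t\in[-2,2]$ there is $\xi\in[-2,2]$ with
$$e(t)=-\tfrac1{24}\,g^{(4)}(\xi)\,(t-t_1)^2(t-t_2)^2.$$
Hence $e$ and $e'$ are $O(G_4)$, and $s=g$ proves claim 2. It also proves claim 3 unless $G_4>8G_5+\beta\epsilon^{-3}$.

In that last case, $|g^{(4)}|\ge G_4/2$ throughout $[-2,2]$. Take $s=\ell-(\beta\epsilon^{-3}/G_4)\,e$, so that $|s'|=O(\beta\epsilon^{-3})$. On $[-1,1]$ we have $e\ge0$, and so $s\ge g$. Writing $d=\mathrm{dist}(t,\{t_1,t_2\})$, we also have
$$s(t)-\phi(t)\le2\beta d-\beta\epsilon^{-3}d^4/48\le O(\beta\epsilon).\qquad∎$$

### 7.2 Bands, slices and groups

The *cost* of a rate vector $\zeta$ on a set $A$ is $\mathsf h^2(\theta\lambda_A,\theta\zeta_A)$. We copy $\mu$ on the first $J=\lceil(\theta L)^{-1/2}\rceil$ cells of width $\sqrt L$. By Lemma 5.1, this costs $O(J\theta L)=o(1)$.

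The other elements lie in $O(\log M)$ *bands* $\{i:\Lambda\le X_i<2\Lambda\}$, where $\Lambda=2^bLJ^2\ge1/\theta$ and $b\ge0$. For each band, we will find a convex combination of permutations of $\mu$, within that band, of cost $\lesssim M^{-2\eta}$. By Fact 3.1, this proves Theorem 5.

Fix a band and rescale:
$$u=8\sqrt{L\Lambda},\qquad x_i=\frac{\lambda_i-\Lambda}u,\qquad y_i=\frac{\mu_i-\Lambda}u.$$
The cost of a rescaled vector $z$ means the cost of $\Lambda+uz$.

*Slice* $j$ consists of the elements of the band with $(X_i-\Lambda)/u\in[j-\frac12,j+\frac12)$. By condition (a), they have $x_i,y_i\in[j-1,j+1]$. *Group* $a$ is the union of the slices with $aT\le j<(a+1)T$. Its size is $k_a$, and its *window* is $W_a=[(a-\frac12)T,(a+\frac32)T]$.

Write $\|g\|_a=\max_{W_a}|g|$, so that $\|g^{(\ell)}\|_a=O(T^{-\ell})\|g\|_a$ for polynomials. Since $Tu=o(\Lambda)$, the windows of nonempty groups correspond to rates in $[\Lambda/2,3\Lambda]$. In particular, the band has at most $2M/\Lambda$ elements.

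If $A$ is the union of slices $j_1,\dots,j_2$, then (1) and (2) give, for every polynomial $g$,
$$\Big|\sum_A\big(g(x_i)-g(y_i)\big)\Big|=O\big(\sqrt{|A|}\big)\max_{[j_1-2,\,j_2+2]}|g'|.\tag{6}$$
Lemma 5.2 applies on each window, with $c\ge\theta\Lambda\ge1$ and $\epsilon\le8\sqrt L\,M^{-\eta}$. So for a vector $z$ on group $a$ with entries in $W_a$,
$$\Big|\sum\big(g(z_i)-g(x_i)\big)\Big|\le\Delta\sqrt{k_a}\,\|g\|_a\ \text{ for all }g\quad\Longrightarrow\quad\mathrm{cost}(z)=O(\Delta^2+M^{-2}).\tag{7}$$

Say that such a $z$ has *slack* $\tau$ if $\sum z_i=\sum x_i$ and $\sum\phi(z_i)\le\sum\phi(y_i)+\tau$ for every convex $1$-Lipschitz $\phi$. These sums run over the group. Taking $z=x$ gives cost $0$ and slack $2k_a$. The next lemma trades cost for slack.

**Lemma 7.2.** *A group of size $k\ge1$ admits*

- *a vector of slack $O(k^{7/8})$ and cost $O(T^{-10}+1/k)$;*
- *a vector of slack $O(k^{1/2})$ and cost $O(T^{-8}+1/k)$.*

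*Proof.* Let $(\ell,\tau)$ be $(5,k^{7/8})$ or $(4,k^{1/2})$. We first seek a fractional solution $\nu=\sum_j\nu_j$, where $\nu_j$ is a positive measure on $[j-2,j+2]$ whose mass is the size of slice $j$. For a large constant $C'$, we require
$$\sum_ig(x_i)-\int g\,d\nu+\int\phi\,d\nu-\sum_i\phi(y_i)\le C'\big(\sqrt k\,\|g^{(\ell)}\|_a+\tau\,\mathrm{Lip}(\phi)\big)\tag{8}$$
for all polynomials $g$ and convex Lipschitz functions $\phi$.

The tuples $(\nu_j)$ form a weakly compact convex set. The left side minus the right side is continuous and affine in $(\nu_j)$, and concave in $(g,\phi)$. By the minimax theorem [Fan53], it suffices to satisfy (8) for each pair $(g,\phi)$ separately.

Fix a pair. Let $b_j=\min_{[j-2,j+2]}(\phi-g)$, and concentrate $\nu_j$ at a minimizer. Let $\alpha_j$ be the right derivative of $\phi$ at $j-2$, and put
$$g_j(t)=g(t)+b_j-\alpha_jt,\qquad\phi_j(t)=\phi(t)-\alpha_jt,\qquad\beta_j=\alpha_{j+4}-\alpha_j.$$
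On $[j-2,j+2]$ we have $g_j\le\phi_j$, and $\phi_j$ is $\beta_j$-Lipschitz. Also $\sum_j\beta_j\le8\,\mathrm{Lip}(\phi)$. The left side of (8) equals
$$\sum_j\alpha_j\sum_{i\in\text{slice }j}(x_i-y_i)+\sum_j\sum_{i\in\text{slice }j}\big(g_j(x_i)-\phi_j(y_i)\big).$$
The $\alpha_j$ are monotone, so summation by parts and (6) bound the first term by $O(\sqrt k)\,\mathrm{Lip}(\phi)$.

For the second term, (6) shows that an $(a',b')$-separator for $g_j,\phi_j$, translated to center $j$, bounds the contribution of slice $j$ by $O(\sqrt k\,a')+kb'$. Part 1 of Lemma 7.1 applies to all but at most $5R$ slices. On the remaining slices, use part 2 if $\ell=4$, and part 3 with $\epsilon=k^{-1/8}$ if $\ell=5$. Summing proves (8).

Now take a $\nu$ that satisfies (8) for all pairs. Cut each $\nu_j$, from left to right, into pieces of unit mass, and let the $z_i$ be their means. Taking $\phi=0$ and $g(t)=\pm t$ in (8) gives $\sum z_i=\sum x_i$. Taking $g=0$ and using Jensen's inequality gives slack $C'\tau$.

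Rounding changes $\int g\,d\nu_j$ by at most $4\|g'\|_a$, and hence changes $\int g\,d\nu$ by $O(\|g\|_a)$. Thus (8), with $\phi=0$, shows that (7) applies with $\Delta=O(T^{-\ell}+k^{-1/2})$. ∎

### 7.3 Assembling the groups

For each nonempty group, let
$$N_a=\min\Big(\sum_{b\le a-2}k_b,\ \sum_{b\ge a+2}k_b\Big),\qquad\omega_a=k_a/N_a\in(0,\infty].$$
Then
$$\sum_a\min(1,\omega_a)=O(\log M).\tag{9}$$
Indeed, $\min(1,k_a/\sum_{b\le a-2}k_b)\le2k_a/(k_a+k_{a-2}+k_{a-4}+\cdots)$. Along each parity class, these terms sum to at most $2(1+\ln M)$. The other side is symmetric.

Call a group *extreme* if $\omega_a>1$. By (9), there are $O(\log M)$ such groups. On them set $z=y$, at total cost $\lesssim T^{-2}$ by (6) and (7). On every other group, choose $z$ as follows.

| Type | Condition | Slack | Cost |
|---|---|---|---|
| light | $k_a\le T\sqrt{N_a}$ | $2k_a$ | $0$ |
| medium | $k_a^{7/8}\le T\sqrt{N_a}<k_a$ | $O(k_a^{7/8})$ | $O(T^{-10}+1/k_a)$ |
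| heavy | $T\sqrt{N_a}<k_a^{7/8}$ | $O(k_a^{1/2})$ | $O(T^{-8}+1/k_a)$ |

Since $k_a\le N_a$, the slack is $O(T\sqrt{N_a})$ in every row.

**Claim 7.3.** *The total cost of $z$ is $\lesssim M^{-2\eta}$.*

*Proof.* A medium or heavy group has $k_a>T^2/\omega_a$. So by (9), the terms $1/k_a$ sum to $\lesssim T^{-2}$.

Suppose there are $B\ge1$ groups of one of these two types. Non-extreme groups have $a\ge2$, so one of them has index at least $B$. This forces $\Lambda/u\ge BT/2$, and so $\Lambda\ge B^2T^2$. The band therefore has at most $2M/(B^2T^2)$ elements. By (9), at least half of the $B$ groups have $\omega_a\lesssim1/B$.

For medium groups, that half has $k_a\gtrsim BT^2$. Hence $B^4T^4\lesssim M\le T^{118/3}$, which gives $BT^{-10}\lesssim T^{-7/6}$.

For heavy groups, $k_a^{3/4}>T^2/\omega_a$, so that half has $k_a\gtrsim(BT^2)^{4/3}$. Hence $B^{13}T^{14}\lesssim M^3$, which gives
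$$BT^{-8}\lesssim(M^3T^{-118})^{1/13}\le M^{-9\eta}.\qquad∎$$

Let $\Pi$ be the convex hull of the permutations of $y$ within the band.

**Claim 7.4.** *The Euclidean distance from $z$ to $\Pi$ is $\lesssim T$.*

*Proof.* Let $S_r$ denote the sum of the $r$ largest entries of a vector, and let $t$ be the $r$-th largest entry of $y$. Then
$$S_r(z)-S_r(y)\le\sum_i\big((z_i-t)_+-(y_i-t)_+\big).$$
We bound the right side group by group.

- Extreme groups, and groups whose windows lie below $t$, contribute zero.
- Groups whose windows lie strictly above $t$ contain fewer than $r$ elements in total. The non-extreme ones form $O(\log M)$ runs. By (6), they contribute $\sum(z_i-y_i)=\sum(x_i-y_i)\lesssim\sqrt r$.
- At most three groups have $t\in W_a$. For such an $a$, every entry of $y$ in the groups $b\ge a+2$ exceeds $t$. So $N_a<r$, and the slack bound gives a contribution of $O(T\sqrt r)$.

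Thus $S_r(z)-S_r(y)\lesssim T\sqrt r$. The same argument applies to $-z$ and $-y$.

Let $\downarrow$ denote decreasing rearrangement. By duality and the rearrangement inequality,
$$\mathrm{dist}(z,\Pi)\le\max_{\|v\|_2\le1}\langle v^\downarrow,z^\downarrow-y^\downarrow\rangle.$$
Summation by parts bounds the contribution of the positive entries of $v^\downarrow$ by
$$\lesssim T\sum_r(v_r^\downarrow)_+\big(\sqrt r-\sqrt{r-1}\big)\le T\sqrt{1+\ln M}.$$
The negative entries are handled in the same way, using $-z$ and $-y$. ∎

*Proof of Theorem 5.* Let $y'\in\Pi$ be nearest to $z$. By Fact 3.1,
$$\mathsf h^2\big(\theta(\Lambda+uz),\theta(\Lambda+uy')\big)\le\frac{\theta u^2}{\Lambda}\|z-y'\|_2^2\lesssim\theta T^2=M^{-2\eta}.$$
By Claim 7.3 and the triangle inequality, $y'$ has cost $\lesssim M^{-2\eta}$, as Section 7.2 required. ∎

## 8 The lower bound: Proof of Theorem 3

Assume $\eta<1/4$, and let $R=\lceil1/\eta\rceil$. Constants depend on $\eta$, and asymptotics are as the integer $B$ tends to infinity.

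### 8.1 The construction

For $a\in[1,2]$, let $\nu_a$ put mass $1/(2a)$ on each of $\pm\sqrt a$, and the rest on $0$. Its odd moments vanish, its $2l$-th moment is $a^{l-1}$ for $l\ge1$, and its mean absolute value is $a^{-1/2}$.

There are priors $\pi_0,\pi_1$ on $[1,2]$ with the same first $R$ moments for which $\gamma_b=\mathbb E_{\pi_b}a^{-1/2}$ satisfies $\gamma:=\gamma_1-\gamma_0>0$. To obtain them, normalize the positive and negative parts of an $(R+1)$-th finite difference. This difference does not annihilate $a^{-1/2}$, whose derivatives have constant sign.

Set $\epsilon=B^{-1/3}$, $k=\lceil B^{5/3}\rceil$ and $n=kB$. Note that $\epsilon\sqrt n\ge B$. Split $[n]$ into clusters of size $k$, indexed by $j=B+1,\dots,2B$. Define
$$Z_0=k\sum_jj,\qquad\phi(t)=\sum_j|t-j|,\qquad F(q)=\sum_i\phi(Z_0q_i),\qquad F_0=k\sum_j\phi(j).$$
Our convex symmetric property is
$$\mathcal P=\{q:F(q)\le F_0+\epsilon n(\gamma_0+\gamma/3)\}.$$

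To draw a distribution *of type* $b\in\{0,1\}$, choose $a_j\sim\pi_b$ independently for each cluster. For $i$ in cluster $j$, independently choose $x_i\sim\nu_{a_j}$ and set $v_i=j+\epsilon x_i$. Output $p=v/\sum_iv_i$.

For each $j$ there is an affine function $\ell_j$, with slope at most $B$ in absolute value, such that $\phi(t)\ge\ell_j(t)+|t-j|$ for all $t$, with equality on $[j-1,j+1]$. By Chebyshev's inequality, with probability $1-o(1)$,
$$\sum_i\phi(v_i)=F_0+\epsilon n(\gamma_b+o(1)),\qquad\max_i|Z_0p_i-v_i|=O\Big(\frac{\epsilon\log B}{\sqrt n}\Big)=o(\epsilon/B).\tag{10}$$
Since $\phi$ is $B$-Lipschitz, a distribution of type $0$ that satisfies (10) lies in $\mathcal P$.

### 8.2 An informed test succeeds

**Lemma 8.1.** *If $p$ has type $1$ and satisfies (10), then $\mathrm{opt}_{\mathcal P}(p)=O(B^{14/3}\log^2B)$.*

*Proof.* Let $\alpha_j=\epsilon\sqrt{a_j}$ and
$$g_j(t)=\ell_j(t)+\frac{3(t-j)^2}{2\alpha_j}-\frac{(t-j)^4}{2\alpha_j^3}.$$
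The identity $|y|-\frac32y^2+\frac12y^4=\frac12|y|(|y|-1)^2(|y|+2)$ shows that $g_j\le\phi$ everywhere, with equality at $j$ and $j\pm\alpha_j$. On $[j-1,j+1]$, all derivatives of $g_j$ of positive order are $O(B)$.

Let $\Gamma=B\log^2B$. On input $q$, write $t_i=Z_0q_i$, and draw two independent Poisson count vectors $X,Y$ with means $\Gamma t_i$. Let $j(i)$ be the integer nearest to $X_i/\Gamma$. Accept if some $j(i)$ is not a cluster index. Otherwise, use $Y$ to compute the unbiased estimate of $\sum_ig_{j(i)}(t_i)$. Reject if and only if it exceeds $F_0+\epsilon n(\gamma_0+\gamma/2)$. This test ignores labels.

By the tail bound in Fact 3.2, with probability $1-o(1)$ either the test accepts immediately, or $|t_i-j(i)|\le1$ for all $i$. In the latter case, the variance formula bounds the conditional standard deviation of the estimate by $O(B\sqrt n/\log B)=o(\epsilon n)$.

If $q\in\mathcal P$, the conditional mean is at most $F(q)$, so the test accepts with probability $1-o(1)$. If $q=p$, then with probability $1-o(1)$ every $j(i)$ is the true cluster of $i$. Since $g_{j(i)}(v_i)=\phi(v_i)$, (10) shows that the conditional mean is $F_0+\epsilon n(\gamma_1+o(1))$. So the test rejects with probability $1-o(1)$.

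Capping the sample size at $\lceil3\Gamma Z_0\rceil=O(B^{14/3}\log^2B)$ adds error $o(1)$. ∎

### 8.3 An uninformed test fails

**Lemma 8.2.** *Let $\Gamma'=B^{5/4-\eta}$. The laws of the count vector $(\mathrm{Poi}(\Gamma'v_i))_i$ under the two types have total variation distance $o(1)$.*

*Proof.* Clusters are independent, so it suffices to bound the distance on one cluster $j$ by $O(B^{-2})$. Its rates are $c+s\sqrt c\,x_i$, where $c=\Gamma'j$ and $s^2=\epsilon^2\Gamma'/j\le B^{-5/12-\eta}$. Put $r=B^{2\eta}$. Then $rs^2=o(1)$ and $kr^2s^8=O(1)$.

Write $\mathcal K_v=\sum_lv^l\kappa_l$. By Fact 3.3, $\|\kappa_l\|_4=O(2^l)$ under $\mathrm{Poi}(c)$. Given $a_j=a$, the counts in the cluster are i.i.d. with law
$$P_a=\mathrm{Poi}(c)\cdot\Big(1+\sum_{l\ge1}a^{l-1}s^{2l}\kappa_{2l}\Big).$$
For complex $|a|\le r$, this defines a complex measure of total mass $1$ that is holomorphic in $a$.

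The term $l=1$ does not depend on $a$, so $\|(P_a-P_1)/\mathrm{Poi}(c)\|_4=O(rs^4)$. Also, $\mathrm{Poi}(c)/P_1\le2/\mathcal K_s$ has bounded $L^2$ norm. Two applications of Cauchy–Schwarz give
$$\|P_a\|_1^2\le1+\sum_y\frac{|P_a(y)-P_1(y)|^2}{P_1(y)}=1+O(r^2s^8)=1+O(1/k).$$
Hence $\|P_a^{\otimes k}\|_1=O(1)$ on the disc, and the $l$-th Taylor coefficient of $a\mapsto P_a^{\otimes k}$ has norm $O(r^{-l})$. The priors lie in $[1,2]$ and share their first $R$ moments. So the two mixtures differ by $O((2/r)^R)=O(B^{-2})$. ∎

*Proof of Theorem 3.* Given $m$, take the largest $B$ for which the bound of Lemma 8.1 is at most $m$. An $m$-tester accepts type $0$, and rejects type $1$, with probability at least $2/3-o(1)$.

With probability $1-o(1)$, the counts in Lemma 8.2 supply at least $\Gamma'nB/2=\Omega(B^{59/12-\eta})$ i.i.d. samples from $p$. So the tester needs more samples than this. Since $m=O(B^{56/12}\log^2B)$, that number exceeds $m^{59/56-\eta}$ for large $m$. ∎

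## 9 Reduction to Theorems 4 and 5

**Claim 9.1.** *If $\mathcal P$ is symmetric, $q'\in\mathcal P$ and $\mathsf h(m'p,m'q')\le1/4$, then $\mathrm{opt}_{\mathcal P}(p)>m'$.*

*Proof.* Suppose a test as in Definition 1.1 uses $m\le m'$ samples. A permuted Poisson count vector, listed in random order, yields $\mathrm{Poi}(m')$ samples from a random relabeling. Run the test if there are at least $m$ samples, and accept otherwise. There are enough samples with probability at least $1/2$. So the rejection probabilities under $p$ and $q'$ differ by at least $2/5>1/4$, a contradiction. ∎

*Proof of Theorems 1 and 2.* Run Algorithm 1. In the tame case, take $M=O(mKD^{12}\log^{12}(KDm))$ and $L=\Theta(D\log M)$. In the convex case, take $M=O_\eta(m^{1/(56/59-5\eta)})$ and $L=\lceil4\log_2M\rceil$. Choose the constants so that $\theta M\ge m$.

With probability at least $9/10$, the distribution $p$ is plausible and no batch exceeds $2M$ samples. We abort if a batch does. On this event, the tester accepts if $p\in\mathcal P$. Conversely, if it accepts, then some $q\in\mathcal P$ is plausible. The distribution $q'$ from Theorem 4 or 5 then lies in $\mathcal P$, and Claim 9.1 gives $\mathrm{opt}_{\mathcal P}(p)>m$.

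A majority vote over $O(\log(1/\delta))$ executions uses $O(M\log M\log(1/\delta))$ samples. Rescaling $\eta$ gives the stated bounds. ∎

*Proof of Corollary 1.3.* We use doubling, as in [BCW25]. At stage $j\ge0$, run a $2^j$-tester with error $\delta/16^{j+1}$, and stop if it rejects. The total probability of a false rejection is at most $\delta$. Once $2^j\ge\mathrm{opt}_{\mathcal P}(p)$, each stage fails to reject with probability at most $1/16$. Going $i$ stages further multiplies the sample bound by at most $3^i\,\mathrm{poly}(i)$. So the expected cost is dominated by the first such stage.

For the lower bound, stop a tracker after ten times its guaranteed expected cost at $\mathrm{opt}=m$. By Markov's inequality this gives an $m$-tester, to which Theorem 3 applies. ∎

## Appendix A: Deferred proofs

### A.1 The examples are tame

Fix a finite set of real exponents that includes $0$ and $1$, and an integer $b_0\ge0$. Let $W$ be the span of the functions $x^a\log^bx$, with $a$ in that set and $0\le b\le b_0$. For any $\Sigma$, let $V$ consist of the functions that agree with some member of $W$ on each component of $[0,1]\setminus\Sigma$, with arbitrary values on $\Sigma$.

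By equivalence of norms, there is a $D$, depending only on $W$, such that
$$\max_{\mathbb D(1,1/2)}|f'|\le2^D\max_{\mathbb D(1,1/4)}|f'|\qquad(f\in W).$$
Since $W$ is invariant under dilation, the same holds at any center $x$ with radii $x/2$ and $x/4$. The three-circle theorem extends it to radii $\rho/2$ and $\rho/4$ for every $\rho\le x$. So $V$ is $(|\Sigma|,D)$-tame.

Taking $\Sigma=\{0,1/n,1\}$ covers the first family of examples. For the second, put the $k$-th largest entry $\tau$ of $q$ in $\Sigma$. The sums of $\mathbf 1[x>\tau]$, $\mathbf 1[x=\tau]$ and $x\mathbf 1[x>\tau]$ then determine the mass of the $k$ heaviest elements. Min-entropy is the case $k=1$. Finally, $q$ is uniform on a subset exactly when $\sum q_i^3=(\sum q_i^2)^2$.

### A.2 Proof of Remark 1.4

Let $p$ be uniform on a random half $S$ of $\mathbb F_2^d$. With high probability, $|S\cap U|\le0.6|U|$ for every subspace $U$ of codimension at most one. All other subspaces have size at most $|S|/2$. So $p$ and all its linear relabelings are at total variation distance at least $0.4$ from the uniform distribution on any subspace.

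Both families have size $2^{O(d^2)}$, so a tournament of pairwise tests separates them with $O(d^2)$ samples. A tester that does not know $S$ needs $\Omega(2^{d/2})$ samples, because collision-free samples have the same law as under the uniform distribution on $\mathbb F_2^d$. ∎
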